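\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\kk}{\mathfrak k}
\newcommand{\LL}{\mathcal L}
\newcommand{\FF}{\mathcal F}
\newcommand{\EE}{\mathcal E}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title[Critical points of semi-stable solutions]{The role of Killing fields and of the dimension in the number of critical points of semi-stable solutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a condition on a domain of the sphere, the plane or the hyperbolic plane under which every positive, semi-stable solution of the Dirichlet problem for $-\Delta u=f(u)$ has exactly one critical point, a non-degenerate maximum. The condition only counts sign changes of the normal components of Killing fields. It is strictly weaker than the star-shapedness and static convexity assumed by Gladiali, Grossi and Provenzano. We also show that results of this kind are confined to surfaces: in every Riemannian manifold of dimension $n\ge3$, including $\R^n$, there are uniformly convex domains with strictly stable solutions having arbitrarily many maxima.
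\end{abstract}
\maketitle

\section{Introduction and statement of the main results}

Denote by $M$ one of the surfaces $\mathbb S^2,\R^2,\mathbb H^2$, of curvature $c=1,0,-1$. Unless stated otherwise, $\Omega\subset M$ is a bounded domain whose boundary is a smooth Jordan curve, with outer unit normal $\nu$ and geodesic curvature $k$. Given $f\in C^1([0,+\infty))$, we study classical solutions of
\begin{equation}\label{eq}
\begin{cases}
-\Delta u=f(u),\quad u>0 & \text{in }\Omega,\\
u=0 & \text{on }\partial\Omega.
\end{cases}
\end{equation}
A solution is \emph{semi-stable} if the first Dirichlet eigenvalue $\lambda_1(\LL)$ of
\[
\LL=-\Delta-f'(u)
\]
is non-negative, and \emph{strictly stable} if it is positive. The model examples of semi-stable solutions are the torsion function ($f\equiv1$) and the first Dirichlet eigenfunction.

\subsection{Discussion}
We are interested in the domains on which all semi-stable solutions, whatever $f$ is, have a single critical point. For the two model problems this is usually deduced from a concavity property.

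\subsubsection{The first Dirichlet eigenfunction}
Log-concavity on convex Euclidean domains goes back to \cite{BL}. For horoconvex domains of $\mathbb H^2$ it was recently proved by Dai, Ennis, Nguyen and Wei \cite{DENW}; see also \cite{ZZ2}. The paper \cite{DENW} moreover obtains horoconvexity of the level sets, by counting the points where $\partial\Omega$ is tangent to a hyperbolic translation with arbitrary axis.

\subsubsection{The torsion function}
Its square root is concave on convex planar domains \cite{ML}. Recent results of this type in curved spaces are \cite{LW,ZZ1}. Star-shaped domains which are almost convex can carry torsion functions with many maxima \cite{GG}.

\subsubsection{General non-linearity}
Here concavity is not available. Superlevel sets in convex planar domains need not be convex \cite{HNS}, even for strictly stable solutions \cite{Z}. Nevertheless, Cabr\'e and Chanillo \cite{CC} proved that a semi-stable solution has a unique, non-degenerate critical point if $\Omega\subset\R^2$ and $k>0$. The case $k\geq0$ is treated in \cite{DGM}, and small perturbations of convex domains in \cite{BDG}. Grossi and Provenzano \cite{GP} brought the method to $\mathbb S^2$ and $\mathbb H^2$ by differentiating $u$ along Killing fields.

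The strongest result we know on these two surfaces is due to Gladiali, Grossi and Provenzano \cite{GGP}. They reach the same conclusion when $f(0)\ge0$, $\Omega$ is uniformly star-shaped with respect to a point $P\in\Omega$, and
\begin{equation}\label{GGP}
Vk-\partial_\nu V>0\ \text{ on }\partial\Omega,\qquad
V=\begin{cases}\cos r&\text{in }\mathbb S^2,\\ \cosh r&\text{in }\mathbb H^2,\end{cases}
\qquad r=\operatorname{dist}(P,\cdot).
\end{equation}
Here ``uniformly'' means that $\langle\nu,\nabla r\rangle>0$ on $\partial\Omega$, with $-P\notin\overline\Omega$ on the sphere. Inequality \eqref{GGP} is a strict form of the \emph{static convexity} of \cite{BW}, and \cite{GGP} raises the question of an extension to static convex domains in general static triples.

\subsubsection{Higher dimensions}
In $\R^n$, $n\ge3$, there are positive results for domains of revolution \cite{CC,DJJY}, while positive mean curvature of the boundary is not enough \cite{DG}. As far as we know, it has remained open whether the theorem of \cite{CC} holds on all uniformly convex domains.

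\subsection{Statement of the main results}
Let $\kk$ be the three-dimensional space of Killing fields of $M$. By a \emph{plane} we mean a two-dimensional linear subspace of $\kk$.

\begin{defn}
For $K\in\kk$, let $\sigma(K)\in\{0,2,4,\dots,\infty\}$ be the number of sign changes of $\langle K,\nu\rangle$ on $\partial\Omega$. That is, $\sigma(K)$ is the supremum of the integers $2m\geq0$ for which $\langle K,\nu\rangle$ is alternately strictly positive and strictly negative at $2m$ cyclically ordered points.
\end{defn}

\begin{theorem}\label{main}
Assume that every plane $\Pi\subset\kk$ satisfies
\begin{equation}\label{H}
\min_{K\in\Pi\setminus\{0\}}\sigma(K)\le2\qquad\text{or}\qquad\sup_{K\in\Pi}\sigma(K)\le4.
\end{equation}
Then every semi-stable solution of \eqref{eq} has exactly one critical point in $\Omega$, and this point is a non-degenerate maximum.

The number $4$ is optimal: in each of $\mathbb S^2,\R^2,\mathbb H^2$ there is a domain with $\sigma(K)\le6$ for all $K\in\kk$ whose torsion function has at least two local maxima.
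\end{theorem}

No sign is imposed on $f(0)$. If $K$ generates the rotations about a point $q$, then $\sigma(K)$ counts the changes of monotonicity of $\operatorname{dist}(q,\cdot)$ along $\partial\Omega$. It is therefore at most the number of normals from $q$ to $\partial\Omega$, counted by their feet. On $\mathbb S^2$ all Killing fields are of this type, and planes correspond to great circles. So the theorem applies if \emph{each great circle contains a point with only two normals}. It also applies if \emph{no point has more than four normals}.

The second result shows that Theorem \ref{main} contains the uniqueness theorems of \cite{DGM,GP,GGP} and the planar one of \cite{CC}. A \emph{static potential} of $(M,g)$ is a function $V$ with $D^2V=-cVg$.

\begin{theorem}\label{static}
Let $V\not\equiv0$ be any static potential such that
\begin{equation}\label{weak}
Vk-\partial_\nu V\ge0\quad\text{on }\partial\Omega.
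\end{equation}
Assume one of the following:
\begin{itemize}
\item[a)] $V$ does not vanish on $\partial\Omega$;
\item[b)] $M=\mathbb S^2$, $\Omega$ is uniformly star-shaped with respect to $P$, and $V=\cos r$.
\end{itemize}
Then every plane satisfies the first alternative in \eqref{H}. In particular, every semi-stable solution of \eqref{eq} has exactly one critical point in $\Omega$, a non-degenerate maximum.
\end{theorem}

Thus equality is allowed in \eqref{GGP}, and $V$ need not be radial. Star-shapedness can be dropped in $\mathbb H^2$, and also in $\mathbb S^2$ when $\partial\Omega$ misses the equator. For instance, the theorem covers every $\Omega\subset\mathbb H^2$ that is convex in the Euclidean sense in the upper half-plane model. Theorem \ref{main} goes further still: in Section \ref{examples} we apply it to domains on which \eqref{weak} fails for every static potential $V\not\equiv0$.

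The third result says that no such statement survives in higher dimensions.

\begin{theorem}\label{high}
Let $(\mathcal M,g)$ be a Riemannian manifold of dimension $n\ge3$, and let $P\in\mathcal M$, $N\geq2$, $\kappa>0$. There exist
\begin{itemize}
\item a smooth domain $\Omega\subset B(P,1/\kappa)$, star-shaped with respect to $P$, all of whose principal curvatures are larger than $\kappa$,
\item a smooth bounded function $f$ with $f>0$ and $f'>0$,
\end{itemize}
and a strictly stable solution $u$ of \eqref{eq} which has a superlevel set with at least $N$ connected components. In particular $u$ has at least $N$ local maxima. Moreover, $u$ is a global minimizer in $H^1_0(\Omega)$ of the energy associated with \eqref{eq}.
\end{theorem}

Hence the theorem of Cabr\'e and Chanillo is false in $\R^n$ for every $n\ge3$. In $\mathbb S^n$ and $\mathbb H^n$, for $\kappa\geq2$, all principal curvatures of these domains exceed $\partial_\nu V/V$, with $V$ as in \eqref{GGP}. So the question of \cite{GGP} has a negative answer for $n\geq 3$, already in space forms. Our $f$ depends on the domain and is not convex, and we make no claim about convex non-linearities such as $e^u$.

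\subsection{Strategy of the proof}
As in \cite{CC,GP,GGP}, we study the zeros of the functions $Z_K=\langle K,\nabla u\rangle$, which solve $\LL Z_K=0$. The proof in \cite{GGP} fixes one plane of Killing fields and needs all its elements to have two boundary zeros. Here the plane is instead selected by the critical points.
\begin{itemize}
\item[$i)$] Semi-stability gives each $Z_K$ a conjugate function $Z_K^*$, linear in $K$.
\item[$ii)$] If $Z_K^*$ takes one value at $m$ zeros of $Z_K$, counted with their order, then $\sigma(K)\ge2m$.
\item[$iii)$] Every $Z_K$ vanishes at every critical point of $u$. So, given two critical points, one linear condition on $K$ forces $\sigma(K)\ge4$. Given a third, a further linear condition forces $\sigma(K)\ge6$. Degenerate critical points behave like multiple ones. As $\dim\kk=3$, this contradicts \eqref{H}.
\end{itemize}
Step $ii)$ is a form of the argument principle. The use of conjugate functions to control interior geometry by boundary oscillations is classical; see Alessandrini and Magnanini \cite{AM} and Alessandrini and Nesi \cite{AN}. The new point is step $iii)$.

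For Theorem \ref{high} we use a long domain with slowly varying cross-section, a device employed for non-convex level sets in \cite{W,Z}. Tuning $f$ through the minimizers on a cross-section also appears in \cite{GRXX}. What we exploit is that boxes in $\R^{n-1}$, unlike intervals, can change shape. We build $N$ non-linearities, each producing negative energy only near its own shape, and superpose them at very different heights.

Section \ref{pre} recalls the tools we need. Sections \ref{proof} and \ref{proof2} contain the uniqueness part of Theorem \ref{main} and Theorem \ref{static}. Section \ref{opt} contains the counterexamples, and Section \ref{examples} some domains to which our results apply.

\section{Preliminaries and notation}\label{pre}

We use a conformal coordinate $z=x+iy$ in which $g=4(1+c|z|^2)^{-2}|dz|^2$. On $\mathbb S^2$ we project from a point outside $\overline\Omega$. Then $\Omega$ is a smooth Jordan domain in $\mathbb C$. We write $\Delta_0$ for the Euclidean Laplacian and $\star$ for the Hodge operator, so that $\star dx=dy$ and $\star dy=-dx$.

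\subsection{Vector fields}\label{fields}
The Killing fields of $M$ are the fields $K=(\nabla H)^\perp$, where $\perp$ is the rotation by $\pi/2$ and
\begin{equation}\label{stream}
H=\frac{\beta_1x+\beta_2y+\beta_3|z|^2}{1+c|z|^2},\qquad \beta\in\R^3.
\end{equation}
Up to a fixed sign, $\langle K,\nu\rangle$ is the arc-length derivative of $H$ along $\partial\Omega$. Hence $\sigma(K)=0$ exactly when $K$ is tangent to $\partial\Omega$. If this happens for some $K\ne0$, then $\partial\Omega$ is a level curve of $H$, so $\Omega$ is a geodesic disk. Centering the disk at $z=0$, we see from \eqref{stream} that all Killing fields not proportional to $K$ then have $\sigma=2$.

For each $p\in M$, the map $K\mapsto K(p)$ sends $\kk$ onto $T_pM$. A solution of \eqref{eq} lies in $C^{2,\alpha}(\overline\Omega)$, and Killing fields commute with $\Delta$. So $Z_K=\langle K,\nabla u\rangle\in C^1(\overline\Omega)$ is a weak solution of
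\begin{equation}\label{ZK}
\LL Z_K=0\ \text{ in }\Omega,\qquad Z_K=-|\nabla u|\langle K,\nu\rangle\ \text{ on }\partial\Omega.
\end{equation}
At a critical point $p$ of $u$ we have
\begin{equation}\label{atp}
Z_K(p)=0,\qquad dZ_K(p)=D^2u(p)(K(p),\cdot).
\end{equation}

\subsection{Static potentials}
These are the affine functions on $\R^2$, and the restrictions of linear functions to $\mathbb S^2\subset\R^3$ or to the hyperboloid $\mathbb H^2\subset\R^{2,1}$. For each $p$, the map $V\mapsto(V(p),\nabla V(p))$ is a linear isomorphism onto $\R\times T_pM$. If $V\not\equiv0$, its zero set is empty or a complete geodesic. If $V,W$ are static potentials, then $V\nabla W-W\nabla V$ has antisymmetric covariant derivative, so it is a Killing field.

\subsection{Nodal sets of solutions of elliptic equations}
In the coordinate $z$, the equation $\LL Z=0$ reads $\Delta_0Z+qZ=0$ with $q\in C(\overline\Omega)$. The following is due to Hartman and Wintner \cite{HW}.

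\begin{theorem}\label{HWt}
Let $Z\in C^1(\Omega)$, $Z\not\equiv0$, be a weak solution of $\Delta_0Z+qZ=0$, and let $Z(p)=0$. Then there are an integer $d\geq1$, called the \emph{order} of the zero, and $a\in\mathbb C\setminus\{0\}$ such that
\[
Z=\Re\big(a(z-p)^d\big)+o(|z-p|^d),\qquad dZ=d\Re\big(a(z-p)^d\big)+o(|z-p|^{d-1}).
\]
\end{theorem}

\section{Proof of Theorem \ref{main} (uniqueness of the critical point)}\label{proof}

Throughout this section $u$ is a semi-stable solution of \eqref{eq}.

\subsection{The conjugate function}
If $\lambda_1(\LL)>0$, let $\varphi$ solve $\LL\varphi=0$ with $\varphi=1$ on $\partial\Omega$. If $\lambda_1(\LL)=0$, let $\varphi$ be a positive first eigenfunction. In both cases $\varphi\in C^1(\overline\Omega)$ solves $\LL\varphi=0$, is positive in $\Omega$, and is constant on $\partial\Omega$.

Let $Z\in C^1(\overline\Omega)$ solve $\LL Z=0$. Then
\begin{equation}\label{div}
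\operatorname{div}\big(\varphi^2\nabla(Z/\varphi)\big)=\operatorname{div}(\varphi\nabla Z-Z\nabla\varphi)=0
\end{equation}
weakly. Since $\Omega$ is simply connected, there is a unique $Z^*\in C^1(\Omega)$ which vanishes at a base point, fixed once and for all, and satisfies
\[
dZ^*=\star(\varphi\,dZ-Z\,d\varphi).
\]
The function $Z^*$ and the map $\Phi_Z=Z/\varphi+iZ^*:\Omega\to\mathbb C$ depend linearly on $Z$. If $p$ is a zero of $Z$ of order $d$, Theorem \ref{HWt} gives
\[
\Phi_Z(z)-\Phi_Z(p)=\frac{\Re(a(z-p)^d)}{\varphi(p)}+i\varphi(p)\Im(a(z-p)^d)+o(|z-p|^d).
\]
Therefore $\Phi_Z-\Phi_Z(p)$ has winding number $d$ on small circles about $p$.

\subsection{Zeros with the same conjugate value force sign changes on $\partial\Omega$}

\begin{proposition}\label{count}
Let $Z\in C^1(\overline\Omega)$, $Z\not\equiv0$, solve $\LL Z=0$. Assume that $2m\geq2$ points divide $\partial\Omega$ into closed arcs on which alternately $Z\ge0$ and $Z\le0$. Let $p_1,\dots,p_l\in\Omega$ be distinct zeros of $Z$, of orders $d_1,\dots,d_l$, at which $Z^*$ takes the same value $\zeta$. Then $d_1+\dots+d_l\le m$.
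\end{proposition}

\begin{proof}
We first perturb $Z$ to make its nodal set regular. Choose $h\in C^\infty(\partial\Omega)$ with simple zeros at the $2m$ division points, no other zeros, and the sign prescribed for $Z$ on each arc. If $\lambda_1(\LL)=0$, then $\partial_\nu\varphi<0$ by Hopf's lemma, and we multiply $h$ by a smooth positive function so that $\int_{\partial\Omega}h\,\partial_\nu\varphi=0$. In either case the Fredholm alternative and $W^{2,p}$ estimates provide $Y\in C^1(\overline\Omega)$ with $\LL Y=0$ and $Y=h$ on $\partial\Omega$.

Let $\varepsilon>0$. On $\partial\Omega$, the function $Z+\varepsilon Y$ vanishes exactly at the division points. These zeros are simple, because there the tangential derivative of $Z$ is zero or has the sign of that of $h$.

The critical points of $w=(Z+\varepsilon Y)/\varphi$ in $\Omega$ are isolated. Indeed, at such a point $p$ we can apply Theorem \ref{HWt} to $Z+\varepsilon Y-w(p)\varphi$, which is non-constant on $\partial\Omega$. So $w$ has regular values $t$ arbitrarily close to $0$. For such $t$, put
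\[
\tilde Z=Z+\varepsilon Y-t\varphi.
\]
If $t$ is small, $\tilde Z$ has exactly $2m$ zeros on $\partial\Omega$, all simple, and $d\tilde Z\ne0$ at its interior zeros. Thus $\{\tilde Z=0\}\subset\overline\Omega$ is a compact $C^1$ one-manifold with $2m$ boundary points. A closed component would bound a disk compactly contained in $\Omega$. By \eqref{div} and the maximum principle $\tilde Z$ would vanish on this disk, which is impossible. Hence $\{\tilde Z=0\}$ consists of exactly $m$ arcs.

At points of these arcs inside $\Omega$ we have $d\tilde Z^*=\varphi\star d\tilde Z$. This has two consequences. First, $\tilde Z^*$ is strictly monotone along each arc, so the equation $\Phi_{\tilde Z}=i\zeta$ has at most $m$ solutions in $\Omega$. Second, at each solution the Jacobian of $\Phi_{\tilde Z}$ is $\tilde Z_x^2+\tilde Z_y^2>0$.

Now fix disjoint small closed disks $B_j\subset\Omega$ about the points $p_j$, such that $\Phi_Z-i\zeta$ has winding number $d_j$ on $\partial B_j$. If $\varepsilon$ and $t$ are small, the same is true of $\Phi_{\tilde Z}-i\zeta$. So $\Phi_{\tilde Z}=i\zeta$ has exactly $d_j$ solutions in $B_j$, and $\sum_jd_j\le m$.
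\end{proof}

We say that $K\in\kk$ has \emph{valence at least $m$} if either $Z_K\equiv0$, or $Z_K^*$ takes one and the same value at distinct zeros of $Z_K$ in $\Omega$ whose orders add up to at least $m$. A single zero of order at least $m$ is allowed.

\begin{corollary}\label{val}
If $K$ has valence at least $m$ and is not tangent to $\partial\Omega$, then $\sigma(K)\ge2m$.
\end{corollary}

\begin{proof}
Some orbit of $K$ crosses $\partial\Omega$ transversally. Since $u>0$ in $\Omega$ and $u=0$ on $\partial\Omega$, the function $u$ is not constant on the part of this orbit entering $\Omega$. Hence $Z_K\not\equiv0$.

We know that $\sigma(K)\geq2$, and we may assume that it is finite. Take $\sigma(K)$ cyclically ordered points where $\langle K,\nu\rangle$ alternates in sign. By maximality, between two consecutive points all the values of one strict sign precede those of the other. So $\partial\Omega$ splits into $\sigma(K)$ closed arcs on which $\langle K,\nu\rangle$ is alternately $\geq0$ and $\leq0$. By \eqref{ZK} the same holds for $Z_K$, and Proposition \ref{count} applies.
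\end{proof}

\subsection{Extra or degenerate critical points select a plane}

\begin{proposition}\label{plane}
Assume that $u$ has more than one critical point in $\Omega$, or a degenerate one. Then there is a plane $\Pi$ such that all $K\in\Pi$ have valence at least $2$, and some $K_0\in\Pi\setminus\{0\}$ has valence at least $3$.
\end{proposition}

\begin{proof}
Since $u$ attains its maximum in $\Omega$, there are three cases. We use \eqref{atp} in each of them.

\smallskip
\noindent\textbf{Case 1: there are at least three critical points $p_1,p_2,p_3$.}
Let $\Pi$ be a plane on which the linear functional $K\mapsto Z_K^*(p_1)-Z_K^*(p_2)$ vanishes. Then choose $K_0\in\Pi\setminus\{0\}$ in the kernel of $K\mapsto Z_K^*(p_1)-Z_K^*(p_3)$.

\smallskip
\noindent\textbf{Case 2: there are exactly two critical points $p_1,p_2$.}
Let $0<\varepsilon<\min\{u(p_1),u(p_2)\}$. The gradient flow of $u$ gives a deformation retraction of $\Omega$ onto the compact surface $\{u\ge\varepsilon\}$, which therefore has Euler characteristic $1$. The field $-\nabla u$ points outward on its boundary. By the Poincar\'e--Hopf theorem \cite{Mi}, the indices at $p_1$ and $p_2$ add up to $1$. They cannot both be $\pm1$, so one of the points, say $p_1$, is degenerate.

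Take $0\ne e\in\ker D^2u(p_1)$ and consider the plane
\begin{equation}\label{Pie}
\Pi=\{K\in\kk:K(p_1)\in\R e\}.
\end{equation}
For $K\in\Pi$, both $Z_K$ and $dZ_K$ vanish at $p_1$, so $K$ has valence at least $2$. Choose $K_0\in\Pi\setminus\{0\}$ with $Z_{K_0}^*(p_1)=Z_{K_0}^*(p_2)$.

\smallskip
\noindent\textbf{Case 3: there is exactly one critical point $p_1$, and it is degenerate.}
Then $p_1$ is the maximum point. Define $e$ and $\Pi$ as in \eqref{Pie}. By Theorem \ref{HWt}, for $K\in\Pi$ we have
\[
Z_K(z)=Q_K(z-p_1)+o(|z-p_1|^2),
\]
where $Q_K$ is a harmonic quadratic form, possibly zero, which depends linearly on $K$. If $\gamma$ is the orbit of $K$ with $\gamma(0)=p_1$, then
\[
(u\circ\gamma)'(t)=Z_K(\gamma(t))=t^2Q_K(K(p_1))+o(t^2).
\]
As $u\circ\gamma$ has a maximum at $0$, we get $Q_K(K(p_1))=0$. The fields with $K(p_1)\ne0$ span $\Pi$, hence $Q_K(e)=0$ for all $K\in\Pi$. Harmonic quadratic forms vanishing at $e$ form a one-dimensional space. So $Q_{K_0}=0$ for some $K_0\in\Pi\setminus\{0\}$. Then $Z_{K_0}$ vanishes identically or has a zero of order at least $3$.
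\end{proof}

\subsection{Conclusion}
Suppose that the conclusion of Theorem \ref{main} fails, and take $\Pi$ and $K_0$ from Proposition \ref{plane}. If a non-zero field in $\Pi$ were tangent to $\partial\Omega$, then by Subsection \ref{fields} the plane $\Pi$ would contain a field with $\sigma=2$. This is excluded by Corollary \ref{val}. So the corollary applies to all of $\Pi\setminus\{0\}$, and gives
\[
\sigma(K)\ge4\ \text{ for all }K\in\Pi\setminus\{0\},\qquad\sigma(K_0)\ge6.
\]
This contradicts \eqref{H}.\qed

\section{Proof of Theorem \ref{static}}\label{proof2}

Complete $V$ to a basis $V,W_1,W_2$ of the static potentials, and set
\[
K_j=V\nabla W_j-W_j\nabla V,\qquad h_j=\langle K_j,\nu\rangle,\qquad h=h_1+ih_2:\partial\Omega\to\mathbb C.
\]
The fields $K_1,K_2$ are linearly independent at each point $p$ with $V(p)\ne0$. Indeed, if $V\nabla W-W\nabla V$ vanishes at $p$, then the static potential $V(p)W-W(p)V$ vanishes at $p$ with its gradient, so $W$ is a multiple of $V$. Any two planes in $\kk$ share a non-zero element. It is therefore enough to show that $\sigma=2$ for all non-zero combinations of $K_1$ and $K_2$.

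\subsection{The curve $h$ winds once around the origin}
In case a), $\partial\Omega$ lies in a component $U$ of $\{V\ne0\}$. The set $U$ is diffeomorphic to $\R^2$, and $(K_1,K_2)$ is a frame on it. The numbers $h_1,h_2$ are the components of $\nu$ in the dual frame, so $h\ne0$. Up to orientation, every frame on $\R^2$ is homotopic to the standard one. Hence Hopf's theorem on turning tangents shows that $h$ has winding number $\pm1$.

In case b), take polar coordinates $(r,\phi)$ at $P$ and choose $W_1+iW_2=e^{i\phi}\sin r$. Then $\cos\phi\,K_1+\sin\phi\,K_2=\nabla r$, so
\[
\Re(e^{-i\phi}h)=\langle\nabla r,\nu\rangle>0.
\]
Thus $h\neq0$, and $h$ has the winding number of $e^{i\phi}$. This is $\pm1$, since $\partial\Omega$ separates $P$ from $-P$.

\subsection{The argument of $h$ is monotone}
Let $T$ be the unit tangent to $\partial\Omega$, and let a prime denote the derivative along $T$. Put $X=(V,W_1,W_2)$, $X_T=X'$ and $X_\nu=\partial_\nu X$. From $\nabla_T\nu=kT$ and $D^2X(T,\nu)=0$ we get $X_\nu'=kX_T$. The last two components of $G=X\times X_\nu\in\R^3$ are $-h_2$ and $h_1$. Moreover
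\[
G=X\times(X_\nu-kX),\qquad G'=X_T\times(X_\nu-kX).
\]
It follows that $G\times G'=\det(X,X_\nu,X_T)\,(kX-X_\nu)$. The first component of this identity is
\[
h_1h_2'-h_2h_1'=\det(X,X_\nu,X_T)\,(Vk-\partial_\nu V).
\]
The determinant never vanishes, because a static potential is determined by its value and gradient at one point. By \eqref{weak}, a continuous argument $\vartheta$ of $h$ is monotone. By the previous subsection its total variation is $2\pi$. So for each $\vartheta_0$ the function
\[
\langle\cos\vartheta_0\,K_1+\sin\vartheta_0\,K_2,\nu\rangle=|h|\cos(\vartheta-\vartheta_0)
\]
changes sign exactly twice.\qed

\section{Optimality of the number of sign changes and of the dimension}\label{opt}

\subsection{Six sign changes are too many}
We complete the proof of Theorem \ref{main} by means of Neumann's ovals. For $0<b<1/2$, let $\Omega_b$ be the bounded domain of $\mathbb C$ enclosed by the inverted ellipse
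\[
z(t)=\frac{\xi(t)}{|\xi(t)|^2},\qquad\xi(t)=2\cos t+ib^{-1}\sin t.
\]
It lies in $\{|z|<1/2\}$, so we may regard it as a domain of $M$. By \eqref{stream},
\[
H(z(t))=\frac{2\beta_1\cos t+\beta_2b^{-1}\sin t+\beta_3}{|\xi(t)|^2+c}.
\]
The numerator of the derivative of this quotient is a trigonometric polynomial of degree at most $3$. Hence $\sigma(K)\le6$ for all $K\in\kk$.

Let $u_b$ be the torsion function of $\Omega_b$. The domain contains the two disks $\{|z\pm1/4|<1/4\}$, so $u_b(\pm1/4)$ is bounded below by a positive constant independent of $b$. The imaginary axis meets $\Omega_b$ in the segment $(-ib,ib)$. Take polar coordinates $(\rho,\omega)$ at $ib$, with $\omega\in(-\pi,\pi)$ measured from the downward direction, and let $\psi=\rho^{1/4}\cos(\omega/3)$. In $\Omega_b$ we have $\rho\le1$, $\psi>0$ and
\[
-\Delta_0\psi=\tfrac7{144}\rho^{-7/4}\cos(\omega/3)\ge\tfrac7{288},\qquad-\Delta_0u_b\le\tfrac{64}9.
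\]
By comparison, $u_b\le C\psi$ with $C$ independent of $b$. So $u_b\le C(2b)^{1/4}$ on $(-ib,ib)$. For small $b$, the function $u_b$ has a local maximum on each side of this segment.\qed

\subsection{Proof of Theorem \ref{high}}
Let $\FF$ be the set of smooth, bounded, non-decreasing functions $f:\R\to[0,\infty)$, $f\not\equiv0$, which vanish on $(-\infty,\delta]$ for some $\delta=\delta(f)>0$. Capital letters denote primitives vanishing at $0$. For $f\in\FF$ and $p\ge1$ we have $0\le F(r)\le C_p|r|^p$. For a box $R\subset\R^{n-1}$, set
\[
\mu_f(R)=\inf\left\{\frac{\int_R|\nabla v|^2}{2\int_RF(v)}:\ v\in H^1_0(R),\ \int_RF(v)>0\right\}\in(0,\infty).
\]
Note that $\mu_{af}(\rho R)=a^{-1}\rho^{-2}\mu_f(R)$ for $a,\rho>0$. The energy
\[
\EE(v)=\int\Big(\frac12|\nabla v|^2-F(v)\Big)dy
\]
takes negative values on $H_0^1(R)$ exactly when $\mu_f(R)<1$.

Since $n-1\ge2$, for $0<\alpha<1$ we can consider the boxes
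\[
R_\alpha=\{y\in\R^{n-1}:|y_1|<\alpha^{-1/2},\ |y_2|<(1-\alpha)^{-1/2},\ |y_i|<1\text{ for }i\ge3\}.
\]
They all have the same first Dirichlet eigenvalue $\lambda=(n-1)\pi^2/4$. We write $m_f(\alpha)=\mu_f(R_\alpha)$. The first lemma says that different non-linearities respond at different rates to a change of shape.

\begin{lemma}\label{slopes}
There are $\alpha_0\in(0,1/2)$ and $f_1,\dots,f_N\in\FF$ such that the derivatives $\ell_j=(\log m_{f_j})'(\alpha_0)$ exist and are pairwise distinct.
\end{lemma}

\begin{proof}
Let $f\in\FF$ and $Q=(-1,1)^{n-1}$. A change of variables gives
\begin{equation}\label{mf}
m_f(\alpha)=\inf_{v\in H_0^1(Q)}\frac{\int_Q\big(\alpha v_{y_1}^2+(1-\alpha)v_{y_2}^2+\sum_{i\ge3}v_{y_i}^2\big)}{2\int_QF(v)}.
\end{equation}
So $m_f$ is concave and symmetric about $1/2$. The infimum is attained. Indeed, the bound $F(r)\le C|r|$ keeps a minimizing sequence bounded in $H_0^1$. The bound $F(r)\le C|r|^p$, with a subcritical $p>2$, keeps it away from $0$. Hence the denominators stay away from $0$, and they converge along a subsequence by Rellich's theorem.

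We claim that $m_f$ is strictly increasing on $(0,1/2]$. If not, it equals a constant $m$ on an open interval around $1/2$. Let $v$ be a minimizer for $\alpha=1/2$. Its quotient in \eqref{mf} is affine in $\alpha$, is at least $m$ on the interval, and equals $m$ at $1/2$. So $v$ is a minimizer for all $\alpha$ in the interval, and for all these $\alpha$
\[
-\alpha v_{y_1y_1}-(1-\alpha)v_{y_2y_2}-\sum_{i\ge3}v_{y_iy_i}=mf(v).
\]
In particular $v\in C^\infty(Q)\cap C(\overline Q)$, and $v>0$ in $Q$ by the strong maximum principle. The identity is affine in $\alpha$, so it also holds for $\alpha=1$. Fix $y_2$ so close to $-1$ that $v<\delta(f)$ on the corresponding slice of $Q$. On this slice $v$ is harmonic in the other $n-2$ variables and has zero boundary values. So it vanishes there, a contradiction. The claim follows.

Now choose a sequence $f_j\in\FF$ with $f_j(r)\le r_+$ and $f_j(r)\to r_+$ for all $r$. Then $m_{f_j}\ge\lambda$. Testing with the first eigenfunction shows that $m_{f_j}\to\lambda$ pointwise. Choose $\alpha_0\in(0,1/2)$ at which all the concave functions $m_{f_j}$ are differentiable. By concavity and the claim, the numbers $(\log m_{f_j})'(\alpha_0)$ are positive. By concavity and the convergence to a constant, they tend to $0$. Hence they take infinitely many values, and we select $N$ of them.
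\end{proof}

Next we merge these non-linearities into one.

\begin{lemma}\label{boxes}
There exist $f\in\FF$, $S>0$, $\gamma\in(0,1)$, a smooth family of centered boxes $R(s)$ for $|s|\le S$, and disjoint non-empty open intervals
\[
I_1<J_1<I_2<\dots<J_{N-1}<I_N
\]
in $(-S,S)$, with the following properties:
\begin{itemize}
\item[a)] the set $\{(s,y):|s|<S,\ y\in R(s)\}$ is convex;
\item[b)] $\mu_f(R(s))<1$ for $s\in\bigcup_jI_j$;
\item[c)] $2\int F(v)\le(1-\gamma)\int|\nabla v|^2$ for $s\in\bigcup_jJ_j$ and $v\in H_0^1(R(s))$.
\end{itemize}
\end{lemma}

\begin{proof}
Put $s_j=-\ell_j/2$ and relabel so that $s_1<\dots<s_N$. Fix $\eta>0$ with $s_{j+1}-s_j>4\eta$ for all $j$, and fix $S>\eta+\max_j|s_j|$. For small $\varepsilon>0$ define
\begin{gather*}
I_j=(s_j-\eta/2,s_j+\eta/2),\qquad J_j=(s_j+2\eta,s_{j+1}-2\eta),\\
R(s)=\Big(1-\frac{\varepsilon s^2}2\Big)R_{\alpha_0+\varepsilon s}.
\end{gather*}
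Each half-width $a(s)$ of $R(s)$ satisfies $a''(s)=-\varepsilon a(0)+O(\varepsilon^2)<0$ on $[-S,S]$. This gives a). Uniformly on $[-S,S]$ we have
\[
\mu_{f_j}(R(s))=m_{f_j}(\alpha_0)\big(1+\varepsilon(\ell_js+s^2)+o(\varepsilon)\big).
\]
Setting $\hat f_j=m_{f_j}(\alpha_0)\big(1+\varepsilon(\eta^2-s_j^2)\big)f_j$, we obtain
\[
\mu_{\hat f_j}(R(s))=1+\varepsilon\big((s-s_j)^2-\eta^2\big)+o(\varepsilon).
\]
We fix $\varepsilon$ so small that, for all $j$,
\begin{equation}\label{thr}
\mu_{\hat f_j}(R(s))<1\ \text{ on }I_j,\qquad\mu_{\hat f_j}(R(s))\ge1+\varepsilon\eta^2\ \text{ on }\textstyle\bigcup_iJ_i.
\end{equation}

For a large number $\Lambda$, define $f\in\FF$ by
\[
F(r)=\sum_{j=1}^N\Lambda^{4j}\hat F_j(\Lambda^{-2j}r).
\]
Testing with $\Lambda^{2j}v$ shows that $\mu_f\le\mu_{\hat f_j}$ for each $j$. This gives b).

To prove c), let $\tau(r)=\min\{(r-\Lambda^{-1})_+,\Lambda-\Lambda^{-1}\}$. Then
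\begin{equation}\label{trunc}
\hat F_j(r)\le\hat F_j(\tau(r))+Cr^2/\Lambda\qquad\text{for all }r\in\R,
\end{equation}
with $C$ independent of $\Lambda$. Indeed, the left side vanishes for $r\le\delta(f_j)$. For $\delta(f_j)\le r\le\Lambda$ we use that $\hat F_j$ is Lipschitz and $|r-\tau(r)|\le1/\Lambda$. For $r\ge\Lambda$ we use $\hat F_j(r)\le Cr$.

Let $s\in\bigcup_iJ_i$ and $v\in H^1_0(R(s))$, and put $v_j=\tau(\Lambda^{-2j}v)\in H_0^1(R(s))$. Almost everywhere, $\Lambda^{2j}\nabla v_j$ equals $\nabla v$ on $\{\Lambda^{2j-1}<v<\Lambda^{2j+1}\}$ and vanishes outside this set. These sets are disjoint. So \eqref{trunc}, \eqref{thr} and Poincar\'e's inequality give
\[
2\int F(v)\le\sum_j2\Lambda^{4j}\int\hat F_j(v_j)+\frac{C}{\Lambda}\int v^2
\le\Big(\frac1{1+\varepsilon\eta^2}+\frac{C}{\Lambda}\Big)\int|\nabla v|^2.
\]
Taking $\Lambda$ large proves c).
\end{proof}

\begin{proof}[Proof of Theorem \ref{high}]
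We keep the objects of Lemma \ref{boxes} and write $\delta=\delta(f)$. Below $L\to\infty$, and constants do not depend on $L$. Functions with zero boundary values are extended by zero.

\smallskip
\noindent\textbf{Step 1: a competitor on a long convex set.}
Let $e(s)=\inf\{\EE(v):v\in H_0^1(R(s))\}\le0$. As $F$ grows linearly, the sets $\{\EE\le0\}$ are bounded in $H^1_0(R(s))$, uniformly in $s$. Pulling back to $Q$, we see that $e$ is finite and continuous. By b), c) and Poincar\'e's inequality, there is $c_0>0$ such that
\begin{equation}\label{e}
e<0\ \text{ on }I_j;\qquad e(s)=0\ \text{ and }\ \EE(v)\ge c_0\int v^2\ \text{ for }s\in J_j,\ v\in H_0^1(R(s)).
\end{equation}
Consider the convex set and the energy
\[
D_L=\{(t,y):|t|<LS,\ y\in R(t/L)\},\qquad E(w)=\int\Big(\frac12|\nabla w|^2-F(w)\Big)dt\,dy.
\]
We claim that there are $w_L\in C_c^\infty(D_L)$ with
\begin{equation}\label{upper}
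E(w_L)\le L\int_{-S}^Se(s)\,ds+o(L).
\end{equation}
Given $\theta>0$, by compactness we can divide $[-S,S]$ into finitely many intervals $A_i$, and find functions $v_i$, such that $v_i\in C_c^\infty(R(s))$ and $\EE(v_i)\le e(s)+\theta$ for all $s\in A_i$. Let $\chi_i$ be a cut-off function with uniformly bounded derivative, supported in the interior of $LA_i$, and equal to $1$ except within distance $1$ of the endpoints. The function $\sum_i\chi_i(t)v_i(y)$ has energy at most $L\int e+2S\theta L+C_\theta$. As $\theta$ is arbitrary, \eqref{upper} follows.

\smallskip
\noindent\textbf{Step 2: the domain and the solution.}
Convex bodies can be approximated from inside by smooth ones with positive principal curvatures \cite{S}. Choose such a domain $\Omega_L\subset D_L$ containing $0$ and the support of $w_L$. Identify $T_P\mathcal M$ isometrically with $\R^n$, and let $\Psi(x)=\exp_P(\rho x)$. As $\rho\to0$, the metrics $\rho^{-2}\Psi^*g$ converge to the Euclidean metric, smoothly on compact sets. Fix $\rho=\rho(L)$ so small that:
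\begin{itemize}
\item $\Psi$ is an embedding of the $1$-neighborhood of $D_L$, and there the coefficients of $g_L=\rho^{-2}\Psi^*g$ differ from the Euclidean ones by at most $1/L$;
\item $\Omega=\Psi(\Omega_L)$ lies in $B(P,1/\kappa)$ and has principal curvatures larger than $\kappa$.
\end{itemize}
This $\Omega$ is star-shaped with respect to $P$.

For $\beta\in(1,2)$, to be chosen in Step 4, set
\[
f_L(r)=f(r)+\frac{\beta+\tanh r}L,\qquad E_L(w)=\int_{\Omega_L}\Big(\frac12|\nabla w|_{g_L}^2-F_L(w)\Big)dv_{g_L}.
\]
The function $f_L$ is smooth and bounded, with $f_L>0$ and $f_L'>0$. So $E_L$ has a minimizer $u_L$ in $H_0^1(\Omega_L)$. It is smooth up to the boundary, positive, semi-stable, and solves $-\Delta_{g_L}u_L=f_L(u_L)$. Then $u=u_L\circ\Psi^{-1}$ is an energy-minimizing solution of \eqref{eq} in $\Omega$ for the non-linearity $\rho^{-2}f_L$.

\smallskip
\noindent\textbf{Step 3: the set $\{u_L>\delta\}$ has at least $N$ components.}
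The estimates in this step are uniform in $\beta$. Poincar\'e's inequality in $y$ gives $\int|w|\le C\sqrt L\,\|\nabla w\|_{L^2}$ for $w\in H^1_0(\Omega_L)$. Hence
\[
E(w)\ge\frac14\int|\nabla w|^2-CL,\qquad|E_L(w)-E(w)|\le\frac CL\int|\nabla w|^2+C.
\]
Since $E_L(u_L)\le0$ and $E(w_L)\le o(L)$, the Dirichlet integrals of $u_L$ and $w_L$ are $O(L)$. Minimality then gives $E(u_L)\le E(w_L)+C$. We drop the $t$-derivative from $E(u_L)$ and use \eqref{upper}, obtaining
\begin{equation}\label{defect}
\int_{-S}^S\big[\EE(u_L(Ls,\cdot))-e(s)\big]\,ds\longrightarrow0.
\end{equation}
The integrand here is non-negative.

If $u_L\le\delta$ on $LI_j\times\R^{n-1}$, then $F(u_L)=0$ there, and the integral in \eqref{defect} is at least $-\int_{I_j}e>0$. So for large $L$ the function $u_L$ exceeds $\delta$ somewhere in each slab $LI_j\times\R^{n-1}$.

By \eqref{e} and \eqref{defect}, $\int_{LJ_j\times\R^{n-1}}u_L^2=o(L)$. Hence there are $t_j=t_j(L)$ with $[t_j-1,t_j+1]\subset LJ_j$ and
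\[
\omega_L:=\max_j\|u_L\|_{L^2((t_j-1,t_j+1)\times\R^{n-1})}\longrightarrow0.
\]
The extension of $u_L$ by zero satisfies $-\Delta_{g_L}u_L\le C$ weakly in the $1$-neighborhood of $D_L$. We apply the local maximum estimate for subsolutions \cite[Theorem 8.17]{GT} on balls of radius $r<1$ centered at points $(t_j,y)\in\Omega_L$. It gives
\[
\sup_yu_L(t_j,y)\le C\big(r^{-n/2}\omega_L+r^2\big).
\]
The right side is less than $\delta$ if we take first $r$ small and then $L$ large. So the $N-1$ hyperplanes $\{t=t_j\}$ miss $\{u_L>\delta\}$, while each of the $N$ regions they bound meets it. Thus this set has at least $N$ components, and each component contains a local maximum point. We fix such an $L$.

\smallskip
\noindent\textbf{Step 4: strict stability.}
The minimum value $\mathcal I(\beta)$ of $E_L$ is concave in $\beta$, being an infimum of affine functions. So it has a second order Taylor expansion at almost every point. Choose such a $\beta\in(1,2)$. Suppose that the linearized operator at $u_L$ has first eigenvalue $0$, with eigenfunction $\varphi>0$. For fixed $A>0$, use $u_L+Ah\varphi$ as a competitor for the parameter $\beta+h$. As $h\to0$ from either side,
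\[
\mathcal I(\beta+h)\le\mathcal I(\beta)-\frac hL\int u_L\,dv_{g_L}-\frac{Ah^2}L\int\varphi\,dv_{g_L}+o(h^2).
\]
The linear term must be that of the Taylor expansion. The quadratic coefficient of the expansion is then at most $-AL^{-1}\int\varphi\,dv_{g_L}$ for every $A$, which is absurd. Hence $u_L$, and with it $u$, is strictly stable.
\end{proof}

\section{Some examples}\label{examples}

\subsection{Domains which are not star-shaped}
As observed in \cite{GGP}, where $V>0$ the quantity $Vk-\partial_\nu V$ is the geodesic curvature of $\partial\Omega$ in the metric $V^{-2}g$. So Theorem \ref{static} covers all smooth domains compactly contained in $\{V>0\}$ which are convex for this metric. Here are three instances.
\begin{itemize}
\item In the upper half-plane model of $\mathbb H^2$, take $V=1/y$. Then $V^{-2}g$ is the Euclidean metric. Its geodesics include the horocycles $\{y=\mathrm{const}\}$.
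\item In $\R^2$, take $V=y$. Then $V^{-2}g$ is a hyperbolic metric on $\{y>0\}$. Its geodesics include the semicircles centered on $\{y=0\}$.
\item In $\mathbb S^2$, take $V=\cos r$. Then $V^{-2}g$ is a hyperbolic metric on a hemisphere. Its geodesics include the arcs of small circles orthogonal to the equator.
\end{itemize}
In each case, take a compact arc of the curve just named, and smooth $V^{-2}g$-convex neighborhoods shrinking to it. If they were star-shaped for $g$ along a sequence, the arc would be star-shaped too. But it contains no geodesic segment of $g$. So sufficiently thin neighborhoods are not star-shaped with respect to any point.

\subsection{Lima\c cons}
Let $\Omega\subset\R^2$ be bounded by $z(t)=e^{it}+ae^{2it}$, $0<a<1/2$. It is non-convex for $a>1/4$, and tends to a cardioid as $a\to1/2$. Along the boundary, $x$, $y$ and $|z|^2$ are trigonometric polynomials of degree at most $2$. By \eqref{stream}, $\sigma(K)\le4$ for all $K$, so Theorem \ref{main} applies for every $a$.

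\subsection{Domains which are not static convex for any potential}
Let $\Omega\subset\R^2$ be bounded by
\[
z(t)=e^{it}+ae^{-2it},\qquad\frac14<a<\frac1{\sqrt5}.
\]
This domain is invariant under the rotation by $2\pi/3$. Its curvature has the sign of $1-8a^2+2a\cos3t$, so it is a rounded triangle with three concave sides. We construct a path of Killing fields with $\sigma=2$ joining some $K$ to $-K$. Such a path meets every plane, so \eqref{H} holds.

Put $b=2a$ and $H_\lambda=y+\lambda\big(x-|z|^2/(3b)\big)$ for $|\lambda|\le1/\sqrt3$. Then
\[
-\frac d{dt}H_\lambda(z(t))=A+\lambda B,\qquad A=b\cos2t-\cos t,\quad B=\sin t+b\sin2t-\sin3t.
\]
With $s=t-2\pi/3$ we have
\[
\frac{\sqrt3}2\Big(A-\frac B{\sqrt3}\Big)=\sin s\,\Big(2\cos^2s+2b\cos s+\frac12\Big),
\]
and the last factor is positive because $b<1$. So $A-B/\sqrt3$ vanishes only at $t=2\pi/3$ and $t=-\pi/3$. Since $A$ is even and $B$ is odd, $A^2-B^2/3$ vanishes only where $|\cos t|=1/2$. It is positive at $t=0$ and $t=\pi$. Hence all zeros of $A+\lambda B$ have $|\cos t|\le1/2$. Writing $\xi=\cos t$, for $|\xi|\le1/2$ we compute
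\begin{align*}
\tfrac12(A'B-AB')&=1-b^2+b\xi(1-3\xi^2+4\xi^4)+2\xi^2(1-2\xi^2)\\
&\ge1-b^2-b|\xi|+\xi^2\ge1-\tfrac54b^2>0.
\end{align*}
So the zeros of $A+\lambda B$ are simple. Their number is therefore independent of $\lambda$, and equals two.

The linear map $(\mathcal SH)(z)=-H(e^{2\pi i/3}z)$ preserves the number and the simplicity of these zeros. It satisfies $\mathcal SH_{1/\sqrt3}=H_{-1/\sqrt3}$ and $\mathcal S^3=-\mathrm{Id}$. Thus the segment $\{H_\lambda\}$ and its images under $\mathcal S$ and $\mathcal S^2$ form the required path.

The example carries over to $\mathbb S^2$ and $\mathbb H^2$, if we take the domain bounded by $\rho z(t)$ with $\rho$ small. After rescaling, the functions \eqref{stream} are the Euclidean ones divided by $1+c\rho^2|z|^2$, and the two simple zeros persist along the compact path.

Finally, suppose that one of these domains satisfies \eqref{weak} for some $V\not\equiv0$. The sum of $V$ and its two rotations has zero gradient at the origin. So it is a multiple of the radial potential $V_0=\cos r$, $1$ or $\cosh r$. But $V_0k-\partial_\nu V_0$ changes sign (for small $\rho$, if $c\neq0$). Hence the multiple is zero, and this forces $Vk-\partial_\nu V\equiv0$. Differentiating along $\partial\Omega$ gives $Vk'=0$. An arc on which $k'\ne0$ would then lie in $\{V=0\}$, which is empty or a geodesic. This is a contradiction.

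\subsection{On the location of the critical points}
Let $p$ be a critical point of a semi-stable solution, and let $K$ generate the rotations about $p$. By \eqref{atp}, $K$ has valence at least $2$. Corollary \ref{val} shows that either $\Omega$ is a disk centered at $p$, or $\operatorname{dist}(p,\cdot)$ has at least two local minima and two local maxima on $\partial\Omega$. So every critical point has at least four normals to $\partial\Omega$, whether or not \eqref{H} holds.

\end{document}
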